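# A McKay correspondence for reductive groups and the elliptic genera of singular phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the McKay correspondence for elliptic genera from finite groups to reductive groups. Under the Calabi–Yau condition, the Borisov–Libgober elliptic genus of a GIT quotient equals a gauge-theoretic integral that involves neither a choice of phase nor a resolution of singularities. Strictly semistable points are allowed. For linear actions the integral is the residue formula of Benini, Eager, Hori and Tachikawa. We also prove Hori's symplectic duality for elliptic genera, the equality of the elliptic genera of Pfaffian double mirrors, and mirror symmetry of elliptic genera for dual toric Calabi–Yau models. The last result includes hybrid models and all Batyrev–Borisov complete intersections.

## 1. Introduction

The phases of Witten's $N=2$ theories [Wi] are the GIT quotients of one $G$-variety. Physics predicts that they share one elliptic genus, given by a residue formula [BEHT]. The best previous mathematical results are these.

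- Borisov and Libgober defined the elliptic genus of a log terminal pair and proved the McKay correspondence for **finite** groups [BL2, BL3]. Waelder made it equivariant [Wa].
- Libgober deduced invariance under certain transitions between phases that are global quotients by finite groups [Li]. When a continuous gauge group is unbroken, he defines the genus through a resolution.
- Liu proved invariance across simple walls between smooth quotients [Liu].
- For smooth quotients, the residue formula follows from Jeffrey–Kirwan localization [BEHT, On].

We prove the prediction in the presence of strictly semistable points. The quotient can then have non-orbifold singularities and no crepant resolution. Motivic integration on Artin stacks [SU] treats stringy Hodge numbers in this situation, but Hodge numbers do not determine the elliptic genus [BL1].

### The main theorem

Let $G$ be a complex reductive group and $A$ a torus. Let $X$ be a smooth $G\times A$-variety that is admissible in the sense of §2.3. Projective varieties are admissible, and so are representations for which $A$ contains the scalars. Let $D=\sum(1-b_j)D_j$ be a simple normal crossing (snc) divisor, with each $D_j$ smooth and invariant and $b_j\in\mathbb Q_{>0}$.

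Call $(X,D)$ *anomaly-free* if every one-parameter subgroup of $G$ acts with weight zero on $K_X+D$ at its fixed points. This holds for $D=0$ and any representation $G\to SL(V)$.

Let $L$ be a linearization for which some stable point has trivial stabilizer, and let $\pi:X^{ss}(L)\to Y$ be the quotient. If $(X,D)$ is anomaly-free, a multiple of $K_X+D$ descends to $Y$. On the free stable locus, a Haar form identifies $K_X$ with $\pi^*K_Y$. This defines a $\mathbb Q$-divisor $\Delta$ by
$$K_X+D=\pi^*(K_Y+\Delta).$$
If $D=0$ and the complement of the free stable locus in $X^{ss}(L)$ has codimension at least two, then $\Delta=0$.

Elliptic genera below are $A$-equivariant. For fixed $\tau$ they are meromorphic functions of $(a,z)\in\operatorname{Lie}A\times\mathbb C$.

**Theorem 1.** *Let $(X,D)$ be admissible and anomaly-free. The integral $Z(X,D)$ defined in (5) has the following properties, for every linearization $L$.*

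1. *$Z(X,D)=Z(X^{ss}(L),D)$.*
2. *If $X^{ss}(L)=X^s(L)$, then $Z(X,D)$ is the orbifold elliptic genus of $([X^{ss}(L)/G],D)$.*
3. *If some $L$-stable point has trivial stabilizer, then $(Y,\Delta)$ is klt and $\operatorname{Ell}(Y,\Delta)=Z(X,D)$.*

The genus of a phase with superpotential is obtained by setting $a=z\rho$, where $\rho$ is the R-symmetry cocharacter [Li].

Let $\theta$ be the odd Jacobi theta function with $\theta'(0)=1$. Put $\Lambda=\mathbb Z+\tau\mathbb Z$ and $\varphi(x)=\theta(x-z)/\theta(x)$.

**Theorem 2.** *Let $G$ be connected with simply connected derived group, with maximal torus $T$ of rank $r$ and Weyl group $\mathcal W$. Let $G\to SL(V)$ be a representation, and let $A\subset GL(V)$ commute with $G$ and contain the scalars. For a generic rational character $\eta$ of $T$,*
$$Z(V,0)=\frac1{|\mathcal W|}\sum_{u_*}\operatorname{JK}_{u_*,\eta}\ \frac{\prod_{w}\varphi(w(u,a))}{\theta(-z)^r\prod_{\delta}\varphi(\delta(u))}\,du. \tag{1}$$
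*Here $w$ runs over the weights of $T\times A$ on $V$, $\delta$ over the roots, and $u_*$ over $\mathfrak t/(X_*(T)\otimes\Lambda)$.*

The right side is the formula of [BEHT]; the residue is recalled in §6. By Theorem 1, it computes the singular elliptic genus of the quotients in part 3.

For example, $SL_2$ acting on $(\mathbb C^2)^n$, $n\ge3$, has as quotient the cone over $\operatorname{Gr}(2,n)$. As $z\to0$, the $n$ poles coming from weights each contribute $1/2$, and the four poles $2u\equiv z$ each contribute $-1/8$. The total is $(n-1)/2$, the stringy Euler number of the cone.

### Double mirrors

For odd $n$, let $\mathrm{Pf}^n_k\subset\bigwedge^2\mathbb C^n$ be the cone of forms of rank at most $2k$. Let $Z^n_k(a_1,\dots,a_n)$ be its elliptic genus for the diagonal torus. This cone is $(\mathbb C^n\otimes\mathbb C^{2k})/\!/Sp_{2k}$, with $\Delta=0$, so $Z^n_k$ is given by (1).

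**Theorem 3.** *Let $n=2k+2l+1$. Then*
$$Z^n_k(a)=\prod_{i<j}\varphi(a_i+a_j)\cdot Z^n_l\left(\tfrac z2-a_1,\dots,\tfrac z2-a_n\right). \tag{2}$$
*If $k,l\ge1$ and $X_k\subset\mathbb P(\mathrm{Pf}^n_k)$ denotes a general linear section of codimension $nk$, then $\operatorname{Ell}(X_k)=\operatorname{Ell}(X_l)$.*

Identity (2) is Hori's duality [Ho] for elliptic genera. The Calabi–Yau varieties $X_k$ and $X_l$ have dimension $2kl-1$ and are usually singular. Borisov and Libgober proved that their stringy Hodge numbers agree [BL4]. Equality of their elliptic genera is a further prediction of the double mirror conjecture; see [Ha].

### Mirror symmetry

Let $N,N^*$ be dual lattices of rank $r$. Let $\nabla\subset N$ and $\nabla^*\subset N^*$ be finite sets with $\langle\nabla^*,\nabla\rangle\ge0$. Suppose there are lattice points $\nu\in\operatorname{int}\operatorname{cone}\nabla$ and $\ell\in\operatorname{int}\operatorname{cone}\nabla^*$ with
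$$\langle\ell,\nabla\rangle=\langle\nabla^*,\nu\rangle=1.$$
A *phase* is the toric orbifold $\mathcal X$ of a regular triangulation of $\operatorname{conv}\nabla$ with vertices in $\nabla$, together with a general potential $W=\sum_{m\in\nabla^*}c_mx^m$. Its genus is $\operatorname{Ell}(\mathcal X,W)=\operatorname{Ell}(\mathcal X)|_{a=z\nu}$. Exchanging $\nabla$ and $\nabla^*$ gives the mirror phases $(\mathcal X^*,W^*)$, as in [Cl, Bo].

**Theorem 4.** *Suppose $W$ has compact critical locus on one phase. Then, for all phases,*
$$\operatorname{Ell}(\mathcal X,W)=(-1)^r\operatorname{Ell}(\mathcal X^*,W^*).$$
*In particular, every Batyrev–Borisov mirror pair of $d$-dimensional Calabi–Yau complete intersections satisfies $\operatorname{Ell}(X)=(-1)^d\operatorname{Ell}(X^*)$.*

The cases previously known, to my knowledge, are Batyrev hypersurfaces [BL1] and Berglund–Hübsch models [BH, Zh]. Libgober asked for an extension to hybrid models [Li, §6]. Theorem 4 gives one for elliptic genera and abelian gauge groups.

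### Sources of the methods

We use Thaddeus's master spaces [Th], the residue argument for elliptic wall crossing [BEHT, Liu], Martin's abelianization [Ma], Kirwan's partial desingularization [Ki], and Włodarczyk's birational cobordisms [Wł]. The main new step is to integrate over a quotient of $X\times\mathfrak g\times G/B$. This quotient is an orbifold even when that of $X$ is not.

## 2. Conventions

Varieties are complex and quasi-projective. Boundaries of klt pairs may have negative coefficients.

### 2.1. Theta functions

Write $e(x)=\exp(2\pi ix)$. Then $\theta(x+1)=-\theta(x)$ and $\theta(x+\tau)=-e(-x-\tau/2)\theta(x)$. Note that $\varphi(x)\varphi(z-x)=1$.

For $\alpha=\alpha_1+\alpha_2\tau$ with $\alpha_i$ real, put
$$\varphi_\alpha(x;c)=e(-\alpha_2c)\frac{\theta(x+\alpha-c)}{\theta(x+\alpha)},\qquad \kappa(x,c)=\frac{\theta(x-c)}{\theta(x)\theta(-c)}.$$
The function $\varphi_\alpha$ depends only on $\alpha$ modulo $\Lambda$, and
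$$\varphi_\alpha(x+\beta;c)=e(\beta_2c)\,\varphi_{\alpha+\beta}(x;c). \tag{3}$$

### 2.2. Elliptic genera

Put $\hat A=A\times\mathbb C^*$. Let $y$ be the character of the second factor, with $c_1(y)=z$. This factor acts trivially on spaces unless indicated. We pass to finite covers to form rational powers of $y$.

An *orbifold* is a stack $\mathcal Y=[U/G]$ with $U$ smooth and the action proper. Its double inertia stack $I^2\mathcal Y$ parametrizes triples $(p,g,h)$, where $g,h$ are commuting automorphisms of $p$. On it, an equivariant bundle $E$ splits as $\bigoplus E_\alpha$, where $(g,h)$ acts on $E_\alpha$ by $(e(\alpha_1),e(\alpha_2))$ and $0\le\alpha_i<1$. In terms of equivariant Chern roots $x$, define
$$\Theta^\circ(E)=\prod_{x\in E_0}\frac{\theta(x)}x\prod_{\alpha\ne0}\prod_{x\in E_\alpha}e(\alpha_2x)\theta(x+\alpha),\qquad \Theta(E)=\operatorname{eu}(E_0)\,\Theta^\circ(E).$$
Here $\operatorname{eu}$ is the equivariant Euler class. Both classes are multiplicative, and $\Theta^\circ$ is invertible. If the $\hat A$-fixed locus is proper, localization defines
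$$\chi(\mathcal Y,E)=\int_{I^2\mathcal Y}\frac{\Theta(E)}{\Theta^\circ(T_{\mathcal Y})}.$$

For an snc divisor $D=\sum(1-b_j)D_j$, put
$$E(\mathcal Y,D)=T_{\mathcal Y}(-\log{\textstyle\sum} D_j)\,y^{-1}\oplus\bigoplus_j\mathcal O(D_j)\,y^{-b_j},\qquad c_D=\prod_j\theta(-b_jz),$$
$$\operatorname{Ell}(\mathcal Y,D)=c_D^{-1}\,\chi(\mathcal Y,E(\mathcal Y,D)).$$
We write $\mathcal E(\mathcal Y,D)$ for the integrand, including $c_D^{-1}$.

In K-theory, $T(-\log\sum D_j)=T-\sum(\mathcal O(D_j)-1)$. So this is the orbifold elliptic genus of [BL3, Wa], normalized to have characteristic series $x\varphi(x)$. It is unchanged by dropping a $D_j$ that is empty or has $b_j=1$, or by splitting a $D_j$ into components.

For a klt pair $(Y,\Delta)$, the genus $\operatorname{Ell}(Y,\Delta)$ is that of its crepant pullback to an equivariant log resolution. It does not depend on the resolution, by [BL2, Wa] or by Proposition 7 with $G=1$.

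### 2.3. Invariant theory

A $G\times\hat A$-variety $M$ is *admissible* if it comes with a $G$-invariant, $\hat A$-equivariant map $p:M\to S$ such that:

- $p$ is a projective morphism followed by an affine one;
- $(p_*\mathcal O_M)^G$ is finite over $\mathcal O_S$;
- $S^{\hat A}$ is complete.

A *linearization* is an equivariant $p$-ample $\mathbb Q$-line bundle $L$. Stability is taken relative to $S$, and $M/\!/_LG$ is projective over $S$. The variety $M^{ss}(L)$ is admissible over $M/\!/_LG$. Call $L$ *regular* if $M^{ss}(L)=M^s(L)$.

We use a standard consequence of the Hilbert–Mumford criterion [Re, Th].

**(G)** Let $f:M'\to M$ be equivariant and projective, and let $L'$ be $f$-ample. For small $\varepsilon>0$, the semistable points of $f^*L+\varepsilon L'$ are the points of $f^{-1}(M^{ss}(L))$ that are $L'$-semistable relative to $M/\!/_LG$. All points of $f^{-1}(M^s(L))$ are stable.

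## 3. Wall crossing

Let $G$ be connected, with Borel subgroup $B\supset T$. Let $o$ be the base point of $\mathcal B=G/B$.

Call an equivariant bundle $E$ on a smooth variety $M$ *balanced* if, in equivariant K-theory,
$$E-T_M+\mathfrak g=R+\sum_iV_i\,(y^{-c_i}-1), \tag{4}$$
where $R$ is a virtual representation of $\hat A$, the $c_i$ are rational, and every one-parameter subgroup of $G$ has weight zero on $\sum c_i\det V_i$ at its fixed points.

**Proposition 5.** *Let $M$ be smooth and admissible, with a $G$-equivariant, $\hat A$-invariant map to $\mathcal B$. If $E$ is balanced, then $\chi([M^{ss}(L)/G],E)$ is the same for all regular $L$.*

*Proof.* Let $L_0,L_1$ be regular, and let $\chi_0,\chi_1$ be the two integrals.

**Step 1: a master orbifold.** For $m\in M$ over $o$, let $T_m$ be the identity component of its stabilizer in $T$. The fibres of $L_0$ and $L_1$ give two characters of $T_m$. Only finitely many such tori and characters occur.

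By (G), twisting each $L_i$ by a small generic $\mathbb Q$-line bundle from $\mathcal B$ preserves its semistable locus. We may therefore assume that the two characters are nonzero when $\dim T_m=1$, and linearly independent when $\dim T_m\ge2$.

Clear denominators and put $P=\mathbb P(L_0\oplus L_1)$, linearized by $\mathcal O(1)$. Let an additional $\mathbb C^*$, with equivariant parameter $s$, scale $L_1$.

We claim that $P^{ss}=P^s$. Otherwise a nontrivial torus in $G$ fixes a semistable point $p$. After translation, $p$ lies over a point $m$ as above, and the identity component $T_p$ of its stabilizer in $T$ is nontrivial. By semistability, $T_p$ acts trivially on $\mathcal O(1)_p$. If $p$ is on one of the two sections, one character of $T_m$ vanishes. If not, both characters vanish on $T_p$, which has codimension at most one in $T_m$. Either case contradicts genericity.

Thus $\mathcal P=[P^{ss}/G]$ is an orbifold, proper over $S$. Its $\mathbb C^*$-fixed locus consists of the two quotients $[M^{ss}(L_i)/G]$ and other components, which we call *walls*.

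**Step 2: normalization.** Suppose a point of a wall lies over $m\in M$. Its stabilizer in $G\times\mathbb C^*$ is one-dimensional and projects isomorphically onto $G_m$. Hence $G_m^\circ$ is the image of an injective cocharacter $\lambda$, which we choose to have weight $k>0$ on $(L_1L_0^{-1})_m$. Since this weight is nonzero, $\lambda$ is central in $G_m$.

Replace both $L_i$ by their $K$-th powers. This does not change the set of such points $m$. Choose $K$ divisible by:

- the orders of all stabilizers on $M^{ss}(L_0)$ and $M^{ss}(L_1)$;
- all numbers $|\pi_0(G_m)|\,w$, with $m$ as above and $w$ a nonzero weight of $\lambda$ on the tangent space of $M$ at $m$.

There are finitely many such numbers. We obtain:

$(*)$ If $\gamma\in G_m$ fixes a nonzero tangent vector of $\lambda$-weight $w\neq0$, then $\gamma$ acts trivially on $(L_1L_0^{-1})_m$.

Indeed, $\gamma^{|\pi_0(G_m)|}=\lambda(t)$ for some $t$, and the fixed vector forces $t^w=1$. Thus $\gamma^K=1$.

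**Step 3: localization.** Put
$$\Xi=\frac{\Theta(E)}{\Theta^\circ(T_M-\mathfrak g)},\qquad F(s)=\int_{I^2\mathcal P}\Xi .$$
Near the origin, the poles of $F$ lie on rational hyperplanes in $\operatorname{Lie}(\hat A\times\mathbb C^*)$. If the equation of such a hyperplane involves $s$, its subtorus surjects onto $\hat A$ and so has proper fixed locus. Localizing to that subtorus shows that $F$ has no pole along the hyperplane. Hence
$$\oint_{|s|=\epsilon}F\,ds=0$$
for small $\epsilon$ and generic $(a,z)$ much smaller than $\epsilon$.

Now write $F$ as a sum over the $\mathbb C^*$-fixed components. The normal lines of the two quotients have weights $1$ and $-1$. By the choice of $K$, stabilizers act trivially on them. These components therefore contribute the residue $\pm(\chi_0-\chi_1)$. It remains to show that each wall contributes zero.

**Step 4: a wall gives an elliptic function.** A wall has the form $\mathcal F=[P_\lambda/H]$. Here $H$ is the centralizer of $\lambda$, and $P_\lambda\subset P^{ss}$ lies over the $\lambda$-fixed locus of $M$. Put $u=\pm s/k$, with the sign chosen so that Chern roots of $\lambda$-weight $w$ have the form $x+wu$, with $x$ independent of $s$.

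The normal bundle $\mathcal N$ of $\mathcal F$ is the part of $T_M-\mathfrak g$ of nonzero $\lambda$-weight. Let $\Xi^0$ be the factor of $\Xi$ formed from the parts of weight zero. The contribution of $\mathcal F$ is
$$f(u)=\int_{I^2\mathcal F}\Xi^0\,\frac{\Theta(E^{\ne0})}{\Theta(\mathcal N)}.$$
By (4), the fraction equals
$$\prod_i\prod\varphi_\alpha(x+wu;c_iz)^{\pm1},$$
where the inner product runs over the Chern roots of $V_i$ with $w\ne0$.

Let $\beta\in k^{-1}\Lambda$. The elements $\lambda(e(\beta_1))$ and $\lambda(e(\beta_2))$ are central in $H$ and act trivially on $P_\lambda$. Multiplying $(g,h)$ by them is an automorphism of $I^2\mathcal F$. It preserves $\Xi^0$ and replaces each $\alpha$ by $\alpha+w\beta$. By (3), the shift $u\mapsto u+\beta$ has the same effect, up to the factor
$$e\Big(\beta_2z\sum_ic_i\operatorname{wt}_\lambda\det V_i\Big)=1.$$
So $f$ is $k^{-1}\Lambda$-periodic. As a function of $s$, it is $\Lambda$-periodic.

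Every pole of $f$ is close to a point $u=\beta$ with $\alpha+w\beta\in\Lambda$ for some summand of $\mathcal N$. For such $\beta$, the elements $g\lambda(e(\beta_1))$ and $h\lambda(e(\beta_2))$ fix a tangent vector of weight $w\ne0$. By $(*)$ they act trivially on $L_1L_0^{-1}$. So do $g$ and $h$, since they fix a point of $P$ off the two sections. Hence $k\beta\in\Lambda$.

Thus the circle $|s|=\epsilon$ encloses all poles of $f$ modulo $\Lambda$. The residues of an elliptic function sum to zero. ∎

## 4. The gauge-theoretic genus

If necessary, embed $G$ in some $GL_n$ and replace $(X,G)$ by $(GL_n\times^GX,GL_n)$. This preserves the hypotheses of Theorem 1, the quotient stacks and the GIT quotients. So we assume from now on that $G$ is connected with simply connected derived group. By Steinberg's theorem on connected centralizers, any two commuting semisimple elements then lie in a common maximal torus.

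Put
$$M=X\times\mathfrak g\,y^{-1}\times\mathcal B,\qquad E=E(X,D)\oplus T_{\mathcal B}.$$
The variety $M$ is admissible over $\operatorname{Spec}_S(p_*\mathcal O_X\otimes\mathbb C[\mathfrak g])^G$, because the fixed locus of the scaling of $\mathfrak g$ on this base is finite over $S$.

Modulo representations of $\hat A$,
$$E-T_M+\mathfrak g=\Big(T_X-\mathfrak g-\sum_j\mathcal O(D_j)\Big)(y^{-1}-1)+\sum_j\mathcal O(D_j)(y^{-b_j}-1).$$
Here $\sum c_i\det V_i=-(K_X+D)$, so $E$ is balanced.

If $L$ is a linearization on $X$ and $\eta$ is generic and ample on $\mathcal B$, then $L+\varepsilon\eta$ is regular for small $\varepsilon>0$. Indeed, its character on each nontrivial torus $T_m$ is nonzero. By Proposition 5,
$$\boxed{\,Z(X,D)=\frac{\chi([M^{ss}/G],E)}{|\mathcal W|\,c_D}\,} \tag{5}$$
does not depend on the regular linearization of $M$.

**Proof of Theorem 1(1).** Use $L+\varepsilon\eta$. The set $X^{ss}(L)\times\mathfrak g$ is a saturated open subset of $(X\times\mathfrak g)^{ss}(L)$. By (G), the part of $[M^{ss}/G]$ over $X^{ss}(L)$ is an orbifold defining $Z(X^{ss}(L),D)$. Its fixed locus is proper, so it is a union of components of the whole fixed locus. We show that the other components contribute zero.

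The infinitesimal action gives an invariant section
$$(x,\xi,b)\longmapsto\xi\cdot x$$
of $T_X(-\log\sum D_j)y^{-1}\subset E$. Suppose it vanishes at a point with $x$ unstable. By Kempf's theorem [Ke], $x$ has a destabilizing cocharacter $\lambda$ whose parabolic subgroup contains $G_x$. Since $\xi\in\operatorname{Lie}G_x$, the limit $\lim_{t\to0}\operatorname{Ad}\lambda(t)\xi$ exists. So $\lambda$ destabilizes $(x,\xi)$, and $(x,\xi,b)$ is unstable by (G).

The section therefore vanishes nowhere on the other fixed components. Being invariant, it lies in $E_0$. Hence $\operatorname{eu}(E_0)=0$ on those components. ∎

**Proof of Theorem 1(2).** By part 1, we may assume $X=X^s(L)$. Then all of $M$ is stable. Let $\mathcal Y=[X/G]$.

Integration along the vector bundle $\mathfrak gy^{-1}$ turns $1/\Theta^\circ(\mathfrak gy^{-1})$ into $1/\Theta(\mathfrak gy^{-1})$. We have $T_{\mathcal Y}=T_X-\mathfrak g$ and $E(\mathcal Y,D)=E(X,D)-\mathfrak gy^{-1}$. Therefore
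$$Z(X,D)=\frac1{|\mathcal W|}\int_{I^2[(X\times\mathcal B)/G]}\mathcal E(\mathcal Y,D)\operatorname{eu}\big((T_{\mathcal B})_0\big).$$
The fibre over $(x,g,h)\in I^2\mathcal Y$ is $\mathcal B^{g,h}$, with tangent bundle $(T_{\mathcal B})_0$. A maximal torus containing $g$ and $h$ acts on this fibre with $|\mathcal W|$ fixed points. So the fibre integral is $|\mathcal W|$. ∎

## 5. The McKay correspondence

We realize birational modifications as wall crossings. When a variety is birational over $Y$ to the product of $Y$ and a torus, crepant pullbacks are formed using the invariant volume form on the torus.

**Lemma 6.** *Let a connected linear algebraic group $H$ act on a klt pair $(Y,\Delta)$. Let $Y'$ be the blow-up of an invariant ideal $I$, and put $Y^\circ=Y\setminus V(I)$. Let $P\to Y$ be the $H$-equivariant quotient map of a proper action of a torus $T'$, equivariantly trivial over $Y^\circ$. Suppose that $P$ and $Y'$ are smooth, and that the crepant pullbacks of $\Delta$ to them are snc.*

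*Then there is a smooth $H\times T'\times\mathbb C^*$-variety $C$ over $Y$ with these properties.*

- *$C$ is projective over a variety affine over $Y$, and its $T'\times\mathbb C^*$-invariant functions are $\mathcal O_Y$.*
- *The crepant pullback $D_C$ of $\Delta$ is snc, with all $b_j>0$.*
- *Two regular linearizations for $T'\times\mathbb C^*$ give the quotients $[P/T']$ and $Y'$, with their crepant boundaries.*

*Proof.* Write $P=\operatorname{Spec}_YR$ with $R\subset\mathbb C(Y)[t_1^{\pm1},\dots,t_k^{\pm1}]$. Choose an invariant coherent subsheaf $\mathcal G$ generating $R$. After replacing $I$ by a power, we have
$$It_i^{\pm1}\subset R,\qquad I\mathcal G\subset\mathcal O_Y[t^{\pm1}].$$
With a new variable $v$, scaled by $\mathbb C^*$, put
$$C_0=\operatorname{Spec}_Y\mathcal O_Y[\,v,\ v\mathcal G,\ v^{-1}I,\ v^{-1}It_i^{\pm1}\,].$$

Inverting $v$ gives $R[v^{\pm1}]$. So $C_+=\{v\ne0\}$ equals $P\times\mathbb C^*$, and the invariants are $\mathcal O_Y$.

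For a local section $f$ of $I$, inverting $f/v$ gives $\mathcal O_Y[I/f][t^{\pm1},(f/v)^{\pm1}]$. These charts form an open set $C_-$, which is a $T'\times\mathbb C^*$-torsor over $Y'$.

For $n\gg0$, these descriptions show that the semi-invariants with the weight of $v^n$ are $\mathcal O_Yv^n$, and those with the weight of $v^{-n}$ are $I^nv^{-n}$. Hence $C_\pm$ are the semistable loci of two characters. The action on each is proper.

Take an equivariant projective log resolution $C\to C_0$ of the boundary and of the complement of $C_+\cup C_-$. It can be chosen to be an isomorphism over $C_+\cup C_-$, where the pair is already snc [BM]. By (G), $C_\pm$ are the semistable loci of regular linearizations on $C$.

Finally, the numbers $b_j$ are log discrepancies for the snc pair
$$\big(Y'\times(\mathbb P^1)^{k+1},\ \Delta_{Y'}+\text{toric boundary}\big).$$
These are nonnegative. They vanish only for divisors whose centre is the product of $Y'$ and a boundary stratum. A divisor of $C$ with such a centre would dominate $Y$. It would then meet $C|_{Y^\circ}=Y^\circ\times T'\times\mathbb C^*$, which is disjoint from the toric boundary. This is impossible, so all $b_j>0$. ∎

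**Proposition 7.** *Let $X'\to X$ be equivariant, projective and birational, with $X'$ smooth and snc crepant pullback $D'$. Then $Z(X',D')=Z(X,D)$.*

*Proof.* Since $X$ is smooth, $X'$ is the blow-up of an invariant ideal. Apply Lemma 6 with $Y=P=X$, $T'=1$ and $H=G\times A$.

Let $U\subset M$ be the semistable locus of a regular linearization. By (G), $U'=X'\times_XU$ is such a locus for $X'$.

The variety $C\times_XU$ is admissible over $U/G$ for the group $G\times\mathbb C^*$. The bundle $E(C,D_C)\oplus T_{\mathcal B}$ on it is balanced, by the computation in §4. Since $G$ acts properly on $U$, a cocharacter along which a point has a limit must lie in $\mathbb C^*$. So the two linearizations of Lemma 6 are regular here, with quotients $[U/G]$ and $[U'/G]$.

On each quotient, the extra torus direction contributes one summand $y^{-1}$ to the bundle. After division by $|\mathcal W|c_{D_C}$, Proposition 5 gives $\theta(-z)Z(X,D)=\theta(-z)Z(X',D')$. ∎

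**Proof of Theorem 1(3).** By part 1, assume $X=X^{ss}(L)$, with base $Y$.

Since stable points exist, Kirwan's partial desingularization applies ([Ki]; see [ER] for general good quotients). It gives an equivariant projective birational map $X_1\to X$ and a regular linearization whose quotient is projective and birational over $Y$. At each step we blow up the closure of Kirwan's centre. These centres are canonical, hence $A$-invariant.

Take a further equivariant log resolution $X_2\to X_1$, with crepant boundary $D_2$. By adding components with $b_j=1$, arrange that $G$ acts freely outside $\bigcup D_{2,j}$. By (G), $X_2$ has a regular linearization. Let $U$ be its semistable locus and $Y_1=U/G$. Proposition 7 and part 2 give
$$Z(X,D)=\operatorname{Ell}([U/G],D_2). \tag{6}$$

Let $\Delta_1$ be the crepant pullback of $\Delta$ to $Y_1$. Étale locally, $(Y_1,\Delta_1)$ is a crepant finite quotient of a smooth klt pair. So it is klt [KM, Prop. 5.20], and so is $(Y,\Delta)$.

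Each stabilizer on $U$ acts faithfully on $\bigoplus\mathcal O(D_{2,j})$; compare [RY]. Indeed, if $\gamma\in G_x$ acts trivially on these lines, its fixed locus is transverse at $x$ to every $D_{2,j}$ through $x$. It therefore meets the free locus, and $\gamma=1$.

Let $P$ be the product of the frame bundles of the lines $\mathcal O(D_{2,j})$ over $[U/G]$, and let $T'$ be its structure torus. By faithfulness, $P$ is a smooth variety, affine over $Y_1$, with $[P/T']=[U/G]$. The canonical sections trivialize $P$ outside the image of the boundary.

Choose an $A$-equivariant log resolution $Y'\to Y_1$ that blows up an ideal whose zero set contains this image. Lemma 6 gives an admissible anomaly-free pair $(C,D_C)$ for $T'\times\mathbb C^*$. Applying part 2 to its two linearizations gives
$$\operatorname{Ell}([U/G],D_2)=Z(C,D_C)=\operatorname{Ell}(Y',\Delta_{Y'})=\operatorname{Ell}(Y,\Delta).$$
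With (6), this proves the theorem. ∎

## 6. The residue formula

Let $Q_1,\dots,Q_p$ be characters of $T$ lying in an open half-space. The Jeffrey–Kirwan residue $\operatorname{JK}_\eta$ is a linear functional on germs with poles along the $Q_i$. It kills homogeneous terms of degree other than $-r$, and fractions whose denominators do not span $\mathfrak t^*$. For a basis chosen among the $Q_i$, it sends $du/(Q_{i_1}\cdots Q_{i_r})$ to $|\det(Q_{i_j})|^{-1}$ if $\eta$ lies in their cone, and to $0$ otherwise. We use the formula [BV, SV]
$$\int_{[(\mathbb C^p)^{ss}(\eta)/T]}f=\operatorname{JK}_\eta\frac{f\,du}{Q_1\cdots Q_p}. \tag{7}$$
In (1), the $Q_i$ at $u_*$ are the $T$-weights $w$ and $\delta$ of those denominators $\theta(w(u,a))$ and $\theta(\delta(u)-z)$ that vanish at $u_*$.

**Proof of Theorem 2.** Put $M_0=V\oplus\mathfrak gy^{-1}$. Choose $B\supset T$ and an ample class on $\mathcal B$ that restricts to the $T$-linearization $\eta$ on $M_0\times\{o\}$. Let
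$$\mathcal Q=[(M_0\times\mathcal B)^{ss}/G],\qquad \mathcal T=[M_0^{ss}(\eta)/T].$$

*Passing from $\mathcal Q$ to $\mathcal T$.* Let $G_c\supset T_c$ be maximal compact subgroups of $G$ and $T$, and let $\mathfrak n$ be the nilradical of $\mathfrak b$. Let $\mu:M_0\to\mathfrak g_c^*$ be the restriction to $M_0\times\{o\}$ of the moment map of $M_0\times\mathcal B$. We choose it invariant under the compact form of $\hat A$. By the Kempf–Ness theorem,
$$\mathcal Q=[\mu^{-1}(0)/T_c],\qquad\mathcal T=[(\mu|_{\mathfrak t_c})^{-1}(0)/T_c].$$
The remaining components of $\mu$ form a section of $(\mathfrak g_c/\mathfrak t_c)^*$ on $\mathcal T$, with zero locus $\mathcal Q$.

We check transversality and orientations. Algebraically $\mathcal Q=[U/B]$, with $U$ open in $M_0^{ss}(\eta)$. Its inclusion in $\mathcal T$ is a smooth section of $[U/T]\to[U/B]$. So its oriented normal bundle is $\mathfrak n$.

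Write $\xi\in\mathfrak b$ as $\xi_1+i\xi_2$ with $\xi_j\in\mathfrak g_c$. The map $\xi\mapsto\xi_2$ identifies $\mathfrak b/\mathfrak t_c$ with $\mathfrak g_c$, and $\mathfrak n$ with $\mathfrak t_c^\perp$. At a zero $m$ of $\mu$,
$$\langle d\mu(\xi m),\xi_2\rangle=\pm\|\xi_2\cdot(m,o)\|^2,$$
with a fixed sign. This form is definite because stabilizers are finite. Restricting to directions tangent to the level set of $\mu|_{\mathfrak t_c}$ shows that the normal derivative of our section is a definite endomorphism of $\mathfrak n$.

That endomorphism is invertible and preserves the orientation of every fixed subspace $\mathfrak n^{g,h}$, since these have even real dimension. Hence $I^2\mathcal Q$ is dual to $\operatorname{eu}(\mathfrak n_0)$ in $I^2\mathcal T$. As $T_{\mathcal B}+\mathfrak n=\mathfrak g/\mathfrak t$, we obtain
$$|\mathcal W|\,Z(V,0)=\chi(\mathcal T,\ Vy^{-1}\oplus\mathfrak g/\mathfrak t). \tag{8}$$

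*Localizing on $\mathcal T$.* Take $(a,z)$ small and generic. An $\hat A$-fixed component of $I^2\mathcal T$ is specified by two data:

- a torsion point $\beta$ of $\mathfrak t/(X_*(T)\otimes\Lambda)$, recording $(g,h)=(e(\beta_1),e(\beta_2))$;
- the element $u_0\in\mathfrak t$, linear in $(a,z)$, that compensates the action of $(a,z)$.

Put $u_*=u_0+\beta$. The component is the $\eta$-quotient of the coordinate subspace of $M_0$ whose weights lie in $\Lambda$ at $(u_*,a,z)$. Conversely, every $u_*$ for which this quotient is nonempty arises exactly once.

The $T$-weights $Q_i$ of that subspace lie in an open half-space. To see this, evaluate $-u_0$ on a cocharacter of $\hat A$ that acts on $M_0$ with positive weights.

Apply (7) to each component in (8). By (3), the resulting fraction is the germ of the integrand of (1) at $u_*$. The exponential factors from (3) cancel, since the $T$-weights of $V$ sum to zero and so do the roots. The summand $\mathfrak ty^{-1}\subset M_0$ gives $\theta(-z)^{-r}$. ∎

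## 7. Proof of Theorem 3

The function $Z^n_k$ is symmetric in the $a_i$. It has three further properties.

**(a)** *It is $1$-periodic in $a_i$, and $a_i\mapsto a_i+\tau$ multiplies it by $e(2kz)$.*

The equivariant anticanonical class of $\mathrm{Pf}^n_k$ is $\det(\mathbb C^n\otimes\mathbb C^{2k})$, of weight $2k\sum a_i$. Apply (3) to the localization formula on a resolution $\tilde Y$.

**(b)** *The product $Z^n_k\prod_{i<j}\theta(a_i+a_j)$ is entire in $a$.*

We use the transfer argument of Bott and Taubes [BT]. Let $\beta=\beta_1+\tau\beta_2$ with $\beta_1,\beta_2\in\mathbb R^n$. Let $\tilde Y^\beta$ be the fixed locus of the pair $(e(\beta_1),e(\beta_2))$. By localization and (3), $Z^n_k(\beta+a)$ is a constant multiple of $\int_{\tilde Y^\beta}\mathcal E$. Here $\mathcal E$ is formed from the eigenvalues of this pair, as in §2.2.

The variety $\tilde Y^\beta$ is proper over the fixed subspace of $\bigwedge^2\mathbb C^n$. Pushing forward to that subspace shows that, near $a=0$, the integral is a holomorphic function divided by the product of the $a_i+a_j$ that are weights of the subspace. This proves (b).

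**(c)** *For $k\ge1$, with $\hat a$ obtained by omitting $a_i$ and $a_j$,*
$$\frac{Z^n_k(a)}{\varphi(a_i+a_j)}\bigg|_{a_i+a_j=0}=Z^{n-2}_{k-1}(\hat a)\prod_{p\ne i,j}\varphi(a_p+a_i)\varphi(a_p+a_j).$$

The subtorus $a_i+a_j=0$ fixes only the line $\mathbb C\,e_i\wedge e_j$. Localize to this subtorus, push forward to the line, and restrict to the point $e_i\wedge e_j$. This identifies the left side with the genus of the slice on which the $(i,j)$ entry equals $1$. Taking the Schur complement identifies the slice equivariantly with $\mathbb C^{2(n-2)}\times\mathrm{Pf}^{n-2}_{k-1}$, which gives the right side.

We also use the following fact. For generic $z$ and $c\neq0$, an entire $1$-periodic function with multiplier $e(cz)$ under translation by $\tau$ is zero, as its Fourier series shows.

**A mass relation.** For $n\ge2l+3$, we claim that
$$Z^n_l(a)\big|_{a_{n-1}+a_n=z}=Z^{n-2}_l(a_1,\dots,a_{n-2}). \tag{9}$$
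Use induction on $l$; the case $l=0$ is trivial. As functions of $a_1$, both sides have multiplier $e(2lz)$ and at most simple poles at $a_1\equiv-a_j$.

For $j=n-1$ or $n$, the residue of the left side contains the factor $\varphi(a_{n-1}+a_n)=\varphi(z)=0$. For $2\le j\le n-2$, the factors in (c) with $p=n-1,n$ cancel, because $\varphi(x)\varphi(z-x)=1$. The residues then agree by induction. So the difference is entire, hence zero.

**Proof of (2).** Use induction on $k$. For $k=0$, the cone $\mathrm{Pf}^n_l$ is the whole vector space, and (2) follows from $\varphi(x)\varphi(z-x)=1$.

For $k\ge1$, both sides have multiplier $e(2kz)$ in $a_n$, since $n-1-2l=2k$. On the right, the poles of $Z^n_l$ at $a_n+a_j\equiv z$ are cancelled by zeros of $\varphi(a_n+a_j)$. At $a_n+a_j=0$, the two corresponding arguments of $Z^n_l$ sum to $z$. So the residues agree by (c), (9) and induction. This proves (2).

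**The linear sections.** Write $Z_k(u)=Z^n_k(u/2,\dots,u/2)$. Let $\tilde P$ be a log resolution of $\mathbb P(\mathrm{Pf}^n_k)$, with hyperplane class $H$ and elliptic class $\mathcal E$ for the crepant boundary.

The total space of $\mathcal O(-H)$ resolves the cone, and its zero section has log discrepancy $nk$. Hence
$$Z_k(u)=\theta(-z)\int_{\tilde P}\mathcal E\,\kappa(u-H,nkz).$$
By Bertini's theorem and adjunction, $\operatorname{Ell}(X_k)=\int_{\tilde P}\mathcal E\,\varphi(H)^{-nk}$.

The function $\Psi_k(u)=Z_k(u)\varphi(u)^{-nk}$ is elliptic, with poles only at $u\equiv0$ and $u\equiv z$. Since $\kappa(x,c)$ has residue $1$ at $x=0$,
$$\operatorname{Res}_{u=0}\Psi_k=\theta(-z)\operatorname{Ell}(X_k).$$
As $\binom n2=nk+nl$, identity (2) gives $\Psi_k(u)=\Psi_l(z-u)$. So the residue at $z$ is $-\theta(-z)\operatorname{Ell}(X_l)$. The two residues sum to zero. ∎

## 8. Proof of Theorem 4

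### 8.1. Duality of cones

For a cone $\sigma$ spanned by a basis $n_i$ of $N$, with dual basis $m_i$, put
$$F_\sigma(x,c)=\prod_i\kappa(\langle m_i,x\rangle,\langle c,n_i\rangle),\qquad x\in N_{\mathbb C},\ c\in N^*_{\mathbb C}.$$
For any pointed full-dimensional rational cone, define $F_\sigma$ by summing over the maximal cones of a projective unimodular subdivision.

If $c_0$ is rational and positive on $\sigma\setminus0$, then $\theta(-z)^rF_\sigma(x,zc_0)$ is the equivariant genus of the affine toric pair with log discrepancy function $c_0$. By meromorphic continuation, $F_\sigma$ does not depend on the subdivision.

**Lemma 8.** $F_\sigma(x,c)=(-1)^rF_{\sigma^\vee}(c,x)$.

*Proof.* We use Brion's polarization trick from lattice point counting. Independence of the subdivision shows that $F$ is additive when a cone is cut by a hyperplane. It therefore extends to a linear function on the span of the indicator functions of rational cones, vanishing on cones of lower dimension.

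It also vanishes on cones containing a line. Indeed, split such a cone integrally as $\mathbb R\times\sigma_1$ and use $\kappa(x,c)+\kappa(-x,-c)=0$.

Duality of cones extends linearly to indicator functions [Ba, Ch. IV]. It sends cones of lower dimension to cones containing a line. So both sides of the lemma are additive under subdivisions of $\sigma$. For unimodular cones, the lemma follows from $\kappa(x,c)=-\kappa(c,x)$. ∎

Put $\sigma=\operatorname{cone}\nabla$ and $\sigma'=(\operatorname{cone}\nabla^*)^\vee\supset\sigma$. For either cone, set
$$\Phi(\cdot)=\theta(-z)^rF_{(\cdot)}(z\nu,z\ell).$$
This specialization is regular for generic $z$: the cocharacter $\nu$ is interior, so its fixed locus on a resolution is compact, and $\ell$ is positive on all rays.

By Theorem 1, every phase has genus $\Phi(\sigma)$. By Lemma 8, every mirror phase has genus $(-1)^r\Phi(\sigma')$. It remains to prove that $\Phi(\sigma)=\Phi(\sigma')$.

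### 8.2. Comparison of the two cones

Let $\mathcal X$ be a phase on which $W$ has compact critical locus. Let $\mathcal X^\circ$ be the complement of the fibre over the vertex of the affine toric variety of $\sigma$.

The critical locus is compact and $\nu$-invariant, so it misses $\mathcal X^\circ$. Hence $W$ cuts out a smooth divisor $\mathcal Z$ of class $\mathcal O(1)$ on the proper toric orbifold
$$\mathcal P=[\mathcal X^\circ/\nu(\mathbb C^*)].$$
The generic stabilizer of $\mathcal P$ is trivial, because $\nu$ is primitive. Put $h=\langle\ell,\nu\rangle>0$ and
$$Q(b)=\int_{I^2\mathcal P}\mathcal E(\mathcal P,0)\,\frac{\Theta(\mathcal O(1)y^{-b})}{\Theta(\mathcal O(1)y^{-1})}.$$

By Theorem 1, we may compute $\Phi(\sigma)$ on the total space of $\mathcal O_{\mathcal P}(-1)$. Its zero section has log discrepancy $h$. Since $\varphi_{-\alpha}(z-H;hz)=\varphi_\alpha(H-z;-hz)$, we get
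$$\Phi(\sigma)=\frac{\theta(-z)}{\theta(-hz)}\,Q(1-h). \tag{10}$$

Choose a smooth projective toric variety $\tilde P$ whose fan in $N/\mathbb Z\nu$ refines both the fan of $\mathcal P$ and the projection of $\partial\sigma'$. Lift its $j$-th primitive ray generator to points $n_j\in\partial\sigma$ and $n_j'\in\partial\sigma'$. Then $n'_j\in N$ and
$$n_j=n_j'+d_j\nu,\qquad d_j=\min_{m\in\nabla^*}\langle m,n_j\rangle\ge0.$$
The monomials of $\nabla^*$ generate a line bundle on $\tilde P$, of class $H'$. By Bertini's theorem, $W$ defines a smooth divisor $\tilde Z$ of this class, transverse to the toric divisors $D_j$ and their intersections.

For rational $b\ge1$, the crepant pullback of $(\mathcal P,(1-b)\mathcal Z)$ to $\tilde P$ is
$$(1-b)\tilde Z+\sum_j(1-b_j)D_j,\qquad b_j=\langle\ell,n_j\rangle-(1-b)d_j>0.$$
By Theorem 1, the two pairs have equal genus. Cancelling the common factor $\theta(-z)/\theta(-bz)$ gives
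$$Q(b)=\int_{\tilde P}\mathcal E\Big(\tilde P,\sum_j(1-b_j)D_j\Big)\frac{\theta(H'-bz)}{\theta(H'-z)}. \tag{11}$$

Both sides are meromorphic in $b$, so (11) holds identically. At $b=1-h$ we have $b_j=\langle\ell,n_j'\rangle>0$, so the integrand is regular there.

The total space of $\mathcal O_{\tilde P}(-H')$ has rays $n'_j$ and $\nu$, and it resolves the toric variety of $\sigma'$. The computation that gave (10) now expresses $\Phi(\sigma')$ as $\theta(-z)/\theta(-hz)$ times the right side of (11) at $b=1-h$. Hence $\Phi(\sigma)=\Phi(\sigma')$.

### 8.3. Complete intersections

Let $X$ be a general complete intersection of dimension $d$, associated with a nef partition $H_1+\dots+H_k=-K$ of a Gorenstein toric Fano variety. The fan of the total space of $\bigoplus\mathcal O(-H_i)$ is supported on a reflexive Gorenstein cone $\sigma$ of dimension $r=d+2k$. The cocharacter $\nu$ scales the fibres, and the mirror nef partition gives the cone $\sigma^\vee$ [BB].

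Resolve the base torically and set $a=z\nu$. The $i$-th fibre direction contributes $\varphi(z-H_i)=\varphi(H_i)^{-1}$, which is the adjunction factor of $H_i$. So $\Phi(\sigma)=\operatorname{Ell}(X)$ by Bertini's theorem, and the same computation applies to $X^*$. Lemma 8 gives $\operatorname{Ell}(X)=(-1)^d\operatorname{Ell}(X^*)$. ∎
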